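# Non-radial entire Ginzburg–Landau solutions in every degree at least nine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta u=(1-|u|^2)u$ has a non-radial entire solution of finite potential energy in every degree $|d|\ge 9$. The number of inequivalent such solutions is at least $(\frac1{32}-o(1))d^2$. Previously, a non-radial solution was known only in one unidentified degree in $\{8,9\}$.

## 1. Introduction

We consider maps $u:\mathbb C\to\mathbb C$ with
$$-\Delta u=(1-|u|^2)u,\qquad \int_{\mathbb C}(1-|u|^2)^2<\infty. \tag{1}$$
Such a map has $|u|\to1$ at infinity, and hence a degree. Conversely, for solutions of the equation, $|u|\to1$ implies the integral condition [CWYY, LYYYZ].

In each degree $d\ge1$ there is a radial vortex $U=f(r)e^{id\theta}$. Two solutions are *equivalent* if they differ by a translation, a rotation, a constant phase and possibly the reflection $u\mapsto\overline{u(\bar z)}$. A solution of degree $d$ is *non-radial* if it is not equivalent to $U$. Negative degrees follow by conjugation.

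In which degrees is $U$ the only solution? This is Brezis' Open Problem 2.4 [B], asked degree by degree.

**Previous results.**

- Mironescu [M] proved uniqueness for $d=1$.
- Ovchinnikov and Sigal [OS] proposed a construction of non-radial solutions. Esposito and Kurzke showed that the coefficient on which it relies vanishes; see the account in [CLWY].
- Chen, Liu, Wei and Yang [CLWY] proved that a non-radial solution exists in at least one of the degrees $8$ and $9$. Their argument does not identify which. They expect it to extend to other pairs of degrees, each requiring further spectral analysis.
- The Morse index of $U$ is computed for $d=2,3$ in [DLMWY], and conditionally, with computer assistance, for $4\le d\le8$ in [R].

To our knowledge, non-uniqueness was not known in any specified degree, nor in infinitely many degrees.

The *order* of a solution of degree $d$ is the number of rotations $g$ of the plane with $u\circ g=e^{id\gamma}u$, where $\gamma$ is the angle of $g$.

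**Theorem 1.**

1. For every $d\ge9$, problem (1) has a non-radial solution of degree $d$ and order $2d-6$.
2. As $d\to\infty$, there are at least $(\frac1{32}-o(1))d^2$ inequivalent non-radial solutions of degree $d$.
3. For all large $d$, every even $n$ with $d\le n\le2d-2$ is the order of a non-radial solution of degree $d$.

Orders $n\ge2d$ are impossible, by the proof of Lemma 3 below.

Theorem 1 follows from a general counting result. From now on, fix
$$n\text{ even},\qquad d\le n\le 2d-2,\qquad m=n-d,\qquad p=d-n/2 .$$
Call a map *symmetric* if $u(e^{2\pi i/n}z)=e^{2\pi id/n}u(z)$ and $u(\bar z)=\overline{u(z)}$. Write $a\cdot b=\operatorname{Re}(a\bar b)$. Let $X$ be the space of symmetric $\zeta$ for which $\nabla\zeta$, $\zeta/(1+r)$ and $U\cdot\zeta$ are in $L^2$. The second variation at $U$ is
$$Q(\zeta)=\int|\nabla\zeta|^2-(1-f^2)|\zeta|^2+2(U\cdot\zeta)^2 .$$
Let $\kappa=\kappa(d,n)$ be the largest dimension of a subspace of $X$ on which $Q\le0$.

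**Theorem 2.** There are at least $p-\kappa$ inequivalent non-radial symmetric solutions of (1) of degree $d$ and order $n$.

For $d=n=8$, [CLWY] find index $3$ and no kernel in this class. Given that computation, Theorem 2 also covers degree $8$. We do not decide the degrees $2\le d\le7$.

**Method.** Our use of the stress-energy tensor is in the spirit of the scheme of Badran and Van Schaftingen [BV] for $p$-harmonic maps. They use a finite-dimensional family of maps with prescribed singularities, reduce stationarity through the stress-energy tensor to finitely many conditions on the singularities, and conclude topologically.

Here, maps with prescribed singularities form a low-energy $(p-1)$-sphere on a large disc. A Borsuk–Ulam minimax, as in [AR], gives critical points above the level of $U$. The stress-energy tensor then forces their vortex degrees to satisfy $\sum d_i=d$ and $\sum d_i^2=d^2$. In our symmetry class, parity shows that these identities prevent vortices from escaping as the disc grows. A related parity restriction appears in [CLWY].

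**Facts used.**

- **(F1)** [HH] We have $0<f<1$ and $f'>0$ for $r>0$. Near $0$, $f/r^d$ is a positive smooth function of $r^2$. At infinity, $1-f^2=d^2r^{-2}+O(r^{-4})$ and $f'=O(r^{-3})$.
- **(F2)** [BMR] A solution of (1) has $|u|\to1$ and $\int(1-|u|^2)^2=2\pi(\deg u)^2$.
- **(F3)** [M] A solution of (1) of degree $d\ge 1$ with $u=O(|z|^d)$ at $0$ equals $cU$, with $|c|=1$.

Define $(Su)(z)=e^{-i\pi d/n}u(e^{i\pi/n}z)$. A symmetric map has the expansion $\sum_kc_k(r)e^{i(d+kn)\theta}$ with real $c_k$, and $S$ multiplies $c_k$ by $(-1)^k$.

**Lemma 3.** Let $u$ be a non-radial symmetric solution of degree $d$. Then $u$ has order $n$, so $Su\ne u$. Any equivalence between $u$ and a symmetric solution fixes the origin, and only finitely many symmetric solutions are equivalent to $u$.

*Proof.* The zero set is compact and nonempty, and the smallest closed disc containing it is centred at $0$. So the rotations and equivalences in question fix $0$.

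If the order exceeded $n$, the rotation group would contain a cyclic group of order $n'\ge2n\ge2d$. All frequencies $d+kn'$ have modulus at least $d$. Hence $u=O(|z|^d)$, contradicting (F3).

In particular, at least two $c_k$ are nonzero. Therefore $c\,u(e^{i\gamma}z)$ has real coefficients for only finitely many $(c,e^{i\gamma})\in S^1\times S^1$. ∎

In Sections 2–5, constants may depend on $d$ and $n$. Set
$$E(u;\Omega)=\int_\Omega\tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2 .$$
Then $E(U;B_R)=\pi d^2\log R+O(1)$. Let $H_R\subset X$ consist of the symmetric maps in $H^1_0(B_R)$, extended by zero. For $\zeta\in H_R$, put
$$I(\zeta)=E(U+\zeta;B_R)-E(U;B_R).$$

## 2. A barrier around $U$, uniform in $R$

For $r\ge1$, write $\xi=\zeta/U$ and $M(r)=\int_0^{2\pi}(i\xi)\cdot\xi_\theta\,d\theta$. Define
$$D(\zeta)=\|\zeta\|_{H^1(B_1)}^2+\int_{r>1}f^2|\nabla\xi|^2+\frac12\int\big(|U+\zeta|^2-f^2\big)^2,$$
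$$T(\zeta)=-\int_{B_1}(2-f^2)|\zeta|^2-\frac{f'(1)}{f(1)}\int_{\partial B_1}|\zeta|^2+2d\int_1^\infty f^2M\,\frac{dr}r .$$
Let $D_0$ be $D$ with its last term replaced by $2\int(U\cdot\zeta)^2$. The equation for $U$ and an integration by parts on $\{r>1\}$ give, for compactly supported $\zeta$,
$$2I=D+T,\qquad Q=D_0+T. \tag{2}$$
A similar decomposition is used in degree one in [GPS].

Since $\operatorname{Im}\xi$ has zero mean on circles, $D_0^{1/2}$ is equivalent to the natural Hilbert norm of $X$. Compactly supported maps are dense in $X$. From $M=2\int\operatorname{Re}\xi\,\partial_\theta\operatorname{Im}\xi\,d\theta$ we get
$$\int_L^\infty|M|\,\frac{dr}r\le \frac{CD_0}{L}.$$
Thus $T$ is weakly sequentially continuous on $X$. So $Q$ is a compact perturbation of $D_0$, and $\kappa<\infty$.

Both forms split over the blocks $c_0$ and $(c_k,c_{-k})$, $k\ge1$. The form
$$q_0(c)=\int_0^\infty\Big(c'^2+\frac{d^2}{r^2}c^2-(1-f^2)c^2\Big)r\,dr$$
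is nonnegative, because $f$ is a positive solution of its equation. The block $k=0$ of $Q/2\pi$ is $q_0(c_0)+2\int f^2c_0^2\,r\,dr$. The block $k\ge1$ is
$$\int_0^\infty\Big[\sum_\pm\Big(c_{\pm k}'^2+\Big(\frac{(d\pm kn)^2}{r^2}-1+f^2\Big)c_{\pm k}^2\Big)+f^2(c_k+c_{-k})^2\Big]r\,dr. \tag{3}$$
For $k\ge2$ we have $|d-kn|\ge d$. Hence every block except $k=1$ is positive definite. On the block $k=1$, we have $S=-1$.

It follows that there is a continuous linear map $\ell:X\to\mathbb R^\kappa$ with $\ell\circ S=-\ell$ such that $Q+|\ell|^2$ is coercive. Coercivity survives small perturbations of $\ell$. By density and antisymmetrisation, we may therefore assume that $\ell$ is integration against maps in $C_c^\infty$.

**Lemma 4.** There is $\eta\in(0,1)$, independent of $R$, with the following property. If $\zeta\in H_R$ and $D(\zeta)\le\eta$, then $I(\zeta)\ge-1$. If also $\ell(\zeta)=0$, then $I(\zeta)\ge\eta D(\zeta)$.

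*Proof.* Let $v=1+\xi$ and
$$e(r)=\int_0^{2\pi}|v_\theta|^2+r^2(1-|v|^2)^2\,d\theta .$$
Then $\int_1^\infty e\,dr/r\le CD$. For almost every $r\ge1$,
$$M(r)=\int_0^{2\pi}(iv)\cdot v_\theta\,d\theta=-2\int_{|z|>r}\det\nabla v .$$
So $|M|\le1$ when $D$ is small.

We claim that then $|M(r)|\le12e(r)/r$. This is clear if $e\ge r/12$. Otherwise, on the circle of radius $r$,
$$\sup(1-|v|)^2\le \frac e{2\pi r^2}+\frac{2e}r\le\frac14 .$$
Writing $v=|v|e^{i\varphi}$ locally, we obtain
$$|M-2\pi\deg v|=\Big|\int(|v|^2-1)\varphi_\theta\,d\theta\Big|\le e/r<1 .$$
Hence $\deg v=0$, and the claim follows. Consequently
$$\int_L^\infty|M|\,\frac{dr}r\le \frac{CD(\zeta)}L\qquad(L\ge1). \tag{4}$$
In particular $|I|\le CD$, which gives the first assertion.

If the second assertion fails, there are compactly supported $\zeta_k\in\ker\ell$ with $s_k^2=D(\zeta_k)\to0$ and $I(\zeta_k)<s_k^2/k$. Along a subsequence, $\zeta_k/s_k\rightharpoonup\zeta$ in $H^1_{\rm loc}$, and
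$$(|U+\zeta_k|^2-f^2)/s_k\to2U\cdot\zeta\quad\text{in }L^2_{\rm loc}.$$
Thus $D_0(\zeta)\le1$ and $\ell(\zeta)=0$. By (4), $T(\zeta_k)/s_k^2\to T(\zeta)$. Now (2) gives $1+T(\zeta)\le0$. So $\zeta\ne0$ and $Q(\zeta)\le0$, contradicting coercivity. ∎

## 3. A sphere of maps with prescribed singularities

Let $\mathbb B=\{\alpha\in\mathbb R^p:\sum|\alpha_j|\le1\}$.

**Lemma 5.** There are continuous maps $h_R:\partial\mathbb B\to H_R$ with $h_R(-\alpha)=Sh_R(\alpha)$ and $\max I\circ h_R\to-\infty$ as $R\to\infty$.

*Proof.* We parametrise signed partitions of an interval as in [HR]. Put $s_0=0$ and $s_j=\frac R4\sum_{i\le j}|\alpha_i|$. Let $\varepsilon_j=\operatorname{sign}\alpha_j$, with either sign if $\alpha_j=0$. With $V(z)=z/\sqrt{1+|z|^2}$, set
$$\Psi_{s,\varepsilon}(z)=\prod_{a^n=\varepsilon}V(z-sa)\prod_{a^n=-\varepsilon}|V(z-sa)|,\qquad v_\alpha=\prod_{j=1}^p\Psi_{s_j,\varepsilon_j}\overline{\Psi_{s_{j-1},\varepsilon_j}} .$$
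The modulus $|\Psi_{s,\varepsilon}|$ does not depend on $\varepsilon$. So $v_\alpha$ is well defined when some $\alpha_j$ vanishes, and it depends continuously on $\alpha$ in $H^1_{\rm loc}$. Also $v_\alpha(e^{i\pi/n}z)=v_{-\alpha}(z)$ and $v_\alpha(\bar z)=\overline{v_\alpha(z)}$.

On $R/2\le r\le R$, write $v_\alpha=e^{g}$, using the principal arguments of the factors $1-\varepsilon s^nz^{-n}$. Then $|g|\le C$, $|\nabla g|\le C/R$ and $|\operatorname{Re}g|\le C/R^2$. On this annulus replace $v_\alpha$ by $e^{(2-2r/R)g}$. The energy of $Uv_\alpha$ there is $O(1)$. Define $h_R(\alpha)=U(v_\alpha-1)$.

In $B_{R/2}$, write $Uv_\alpha=\varrho e^{i\Theta}$. The modulus satisfies $\int|\nabla\varrho|^2+(1-\varrho^2)^2\le C$. The phase has charges $e_i$ at points $b_i$, listed with repetition:

- a charge $d$ at the origin;
- for each $j$ and each $a$ with $a^n=\varepsilon_j$, a charge $+1$ at $s_ja$ and a charge $-1$ at $s_{j-1}a$.

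Let $P=\sum e_i(z-b_i)^\perp/(1+|z-b_i|^2)$. Since $\varrho\le C|V(z-b_i)|$ for each $i$, we have $\|\varrho(\nabla\Theta-P)\|_2\le C$. Expanding the square gives, uniformly in $\alpha$,
$$\int_{B_R}|P|^2=2\pi\sum_{i,j}e_ie_j\log\frac R{1+|b_i-b_j|}+O(1)=2\pi\int_1^{R/4}\Lambda(s)\frac{ds}s+O(1),$$
where $\Lambda(s)=\sum_{|b_i-b_j|<s}e_ie_j$.

Outside a set of $s$ of bounded $ds/s$-measure, no distance $|b_i-b_j|$ lies in $[s,ns]$. For such $s$, the relation $|b_i-b_j|<s$ is an equivalence relation. Then $\Lambda(s)$ is the sum of the squared total charges of the classes.

The class of the origin has charge $d-n$, by telescoping. Any other class lies outside $B_{ns}$, so it consists of all the charges in a segment of a single ray. On a ray, the charges are the signed endpoints of non-overlapping intervals. Such a class therefore has charge $0$ or $\pm1$. There are at most $n(2p-1)$ such classes, so
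$$\Lambda(s)\le(d-n)^2+n(2p-1)=d^2-n .$$
Hence $I(h_R(\alpha))\le-\pi n\log R+C\sqrt{\log R}$. ∎

## 4. Compactness from the stress-energy tensor

When the limit exists, write $\mathcal E(u)=\lim_{L\to\infty}[E(u;B_L)-E(U;B_L)]$.

**Proposition 6.** Let $R_k\to\infty$ and $\delta_k\to0$, and let $\chi\in C_c^\infty$ be symmetric. Suppose that $u_k\in U+H_{R_k}$ satisfies
$$-\Delta u_k=(1-|u_k|^2)u_k+\delta_k\chi\ \text{ in }B_{R_k},\qquad I(u_k-U)\ge0 .$$
Then a subsequence converges in $C^1_{\rm loc}$ to a symmetric solution $u_\infty$ of (1) of degree $d$, and $I(u_k-U)\to\mathcal E(u_\infty)$.

*Proof.* We drop the index $k$ and pass to subsequences freely. The maximum principle and elliptic estimates give $|u|\le2$ and $|\nabla u|\le C$. Put $\psi=1-|u|^2$ and $\mu=\psi^2$. Since $u=U$ on $\partial B_R$, Pohozaev's identity gives
$$\int_{B_R}\mu+R\int_{\partial B_R}|u_r|^2=2\pi d^2+o(1). \tag{5}$$

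The nonempty set $\{|\psi|\ge1/8\}$ is therefore covered by a bounded number of unit discs. After grouping these, it lies in a fixed number of discs $B_{L_0}(x_i)$, where $|\psi(x_i)|\ge1/8$ and $|x_i-x_j|\to\infty$ for $i\neq j$. For $L\ge L_0$, let $\Omega_L=B_R\setminus\bigcup_i B_L(x_i)$.

**Step 1: the stress-energy identity.** The trace-free part of the stress-energy tensor is
$$\omega=|\partial_1u|^2-|\partial_2u|^2-2i\,\partial_1u\cdot\partial_2u .$$
The equation gives
$$\partial_{\bar z}\omega=\tfrac12\partial_z\mu+F. \tag{6}$$
Here $F$ is supported in $\operatorname{supp}\chi$ and $\|F\|_\infty\to0$. Rotational symmetry gives $\int F=0$.

If $\sigma_1\ge\sigma_2$ are the singular values of $\nabla u$, then $|\omega|=\sigma_1^2-\sigma_2^2$. Where $u\ne0$, we also have $\sigma_2\le|\nabla|u||$. Hence
$$|\nabla u|^2\le|\omega|+|\nabla\psi|^2\quad\text{on }\Omega_{L_0}. \tag{7}$$

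On $\partial B_R$, $\mu$ is a constant of size $O(R^{-4})$. Let $\tilde\mu$ be $\mu$ minus this constant, extended by zero. Let $\mathcal C$ be convolution with $1/(\pi z)$. The Cauchy–Pompeiu formula gives
$$\omega=\tfrac12\mathcal C\partial_z\tilde\mu+\mathcal CF+g, \tag{8}$$
where $g$ is the Cauchy integral of $\omega|_{\partial B_R}$.

We have $|\mathcal CF|\le o(1)(1+r)^{-2}$. By (5), $\int_{\partial B_R}|\omega|\le C/R$, so $\|g\|_{L^1(B_R)}\le C$. The boundary Fourier coefficients satisfy $|\hat\omega_l|\le CR^{-2}$ and, since $\omega$ is bounded, $\sum|\hat\omega_l|^2\le CR^{-2}$. Splitting the following sum at $l=R$ shows that
$$\|g\|_{L^2(B_R)}^2=\pi R^2\sum_{l\ge0}\frac{|\hat\omega_l|^2}{l+1}\to0 .$$

**Step 2: no diffuse potential energy.** The Beurling transform $\mathcal C\partial_z$ is an $L^2$ isometry with kernel $-1/(\pi z^2)$. Split $\tilde\mu$ into its parts on and off $\Omega_L$. Since $\mu\le1/64$ on $\Omega_L$, (8) gives
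$$\|\omega\|_{L^2(\Omega_{2L})}\le\frac1{16}\Big(\int_{\Omega_L}\mu\Big)^{1/2}+\frac CL+o(1).$$

Next, $\psi$ satisfies
$$-\Delta\psi+2|u|^2\psi=2|\nabla u|^2-2\delta\,u\cdot\chi .$$
Multiply by $\phi^2\psi$, where the cutoff $\phi$ vanishes off $\Omega_{2L}$, equals $1$ on $\Omega_{3L}$, and has $|\nabla\phi|\le C/L$. The boundary term is $O(1/R)$. On $\Omega_{2L}$ we have $|u|^2\ge7/8$, and (7) gives
$$2|\psi||\nabla u|^2\le\psi^2+|\omega|^2+\tfrac14|\nabla\psi|^2 .$$
It follows that
$$\frac12\int_{\Omega_{3L}}(|\nabla\psi|^2+\mu)\le\int_{\Omega_{2L}}|\omega|^2+\frac C{L^2}+o(1).$$
So the finite number $\vartheta=\lim_L\limsup_k\int_{\Omega_L}\mu$ satisfies $\vartheta/2\le\vartheta/256$. Hence $\vartheta=0$, and
$$\lim_{L\to\infty}\limsup_k\int_{\Omega_L}(|\nabla\psi|^2+\psi^2)=0,\qquad\int_{B_R}|\nabla\psi|^2\le C. \tag{9}$$

**Step 3: the potential energy is maximal.** By (9), $\|\nabla\tilde\mu\|_1\le C$. Write $1/(\pi z)=K_0+K_1$, where $K_0\in L^1$, and $K_1$ is smooth and equals $1/(\pi z)$ for $|z|\ge1$. Then
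$$\|\mathcal C\partial_z\tilde\mu\|_{L^1(B_R)}\le C+\|\tilde\mu\|_1\|\partial_zK_1\|_{L^1(B_{2R})}\le C+2\|\tilde\mu\|_1\log R .$$
With (7) and (8), this gives
$$2E(u;B_R)\le\Big(\int\mu+o(1)\Big)\log R .$$
On the other hand, $E(u;B_R)\ge\pi d^2\log R-C$ by hypothesis. Thus (5) yields
$$\int\mu\to2\pi d^2,\qquad R\int_{\partial B_R}|u_r|^2\to0. \tag{10}$$

**Step 4: conditions on the singularities.** By (10), $z^2\omega\to-d^2$ on $\partial B_R$, in $L^1(d\theta)$. Multiply (6) by $z^{l+1}R^{-l}$ and apply Stokes' theorem. For each $l\ge1$,
$$(l+1)\int(z/R)^l\tilde\mu=-\int_0^{2\pi}e^{il\theta}\,(z^2\omega)|_{r=R}\,d\theta+o(1)\to0 .$$
Let $a_i=\lim x_i/R$ and $\mu_i=\lim_L\lim_k\int_{B_L(x_i)\cap B_R}\mu>0$. By (9), $\sum\mu_ia_i^l=0$ for every $l\ge1$. Group equal values of $a_i$. Vandermonde's determinant and the positivity of the $\mu_i$ then force every $a_i=0$.

Hence $u(x_i+\cdot)$ converges to an entire solution of (1), of some degree $d_i$. By (F2), $\mu_i=2\pi d_i^2$, so $d_i\ne0$. Additivity of the degree, (9) and (10) give
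$$\sum d_i=d,\qquad\sum d_i^2=d^2. \tag{11}$$

**Step 5: parity.** At most one sequence $x_i$ is bounded. Let $d_0$ be its degree, or $0$ if there is none. Rotation by $2\pi/n$ permutes the remaining clusters in orbits of exactly $n$ elements and preserves their degrees.

Suppose there is such an orbit. Let $\sum'$ denote a sum over orbit representatives, and put $\nu=\sum'd_i$. By (11), $d_0=d-n\nu$ and
$$0<\sum\nolimits'd_i^2=\nu(2d-n\nu).$$
Since $n\ge d$, this forces $\nu=1$. Then $\sum'd_i^2=2d-n$ is even. But $\sum'd_i^2\equiv\nu=1\pmod2$, a contradiction.

So there is just one cluster, and it is bounded. Therefore $u$ converges locally to a symmetric solution $u_\infty$ of (1) of degree $d$.

**Step 6: convergence of the energy.** Fix a large $s_0$. For $s\ge s_0$, write $u=\varrho e^{i(d\theta+\varphi)}$ on $A_s=B_R\setminus B_s$, with $\varphi=0$ on $\partial B_R$. The function $\varphi$ is odd in $\theta$, and $\operatorname{div}(\varrho^2\nabla(d\theta+\varphi))=0$. Testing with $\varphi$ gives
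$$\int_{A_s}\varrho^2|\nabla\varphi|^2=d\int_{A_s}\frac{\psi\varphi_\theta}{r^2}-\int_{\partial B_s}\varrho^2\varphi\varphi_r .$$
By Wirtinger's inequality,
$$\int_{A_s}|\nabla\varphi|^2\le\frac C{s^2}+Cs\int_{\partial B_s}|\nabla\varphi|^2 .$$
Taking $s=s_0$ bounds $\int_{A_{s_0}}|\nabla\varphi|^2$ uniformly in $k$. Averaging over $s\in(\sqrt L,L)$ with weight $ds/s$ then gives $\int_{A_L}|\nabla\varphi|^2\le C/\log L$.

The energy density minus $d^2/(2r^2)$ equals
$$\frac12|\nabla\varrho|^2+\frac12\varrho^2|\nabla\varphi|^2+\frac{\psi^2}4-\frac{d^2\psi}{2r^2}+\frac{d(1-\psi)\varphi_\theta}{r^2}.$$
Since $\int\varphi_\theta\,d\theta=0$, (9) shows that its integral over $A_L$ tends to $0$ as $k\to\infty$ and then $L\to\infty$. The same holds for $U$. Together with local convergence, this shows that $\mathcal E(u_\infty)$ exists and equals $\lim I(u_k-U)$. ∎

## 5. Proof of Theorem 2

Assume $p>\kappa$. Let $\mathcal K$ be the set of symmetric solutions of (1) of degree $d$ for which $\mathcal E$ exists and is positive. They are non-radial, since the only symmetric solutions equivalent to $U$ are $\pm U$.

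If $\mathcal K$ is infinite, Lemma 3 finishes the proof. So suppose it is finite. By Lemma 3, $\mathcal E$ takes the same value on equivalent elements of $\mathcal K$. It suffices to show that $\mathcal E(\mathcal K)$ has at least $p-\kappa$ elements.

**A perturbed functional.** No element of $\mathcal K$ is fixed by $S$. So there is a symmetric $\chi\in C_c^\infty$ with $S\chi=-\chi$ such that $\lambda(u)=\int\chi\cdot u$ satisfies $|\lambda|>2$ on $\mathcal K$. Note that $\lambda(U)=0$.

Choose an even smooth function $\beta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. On $H_R$, set
$$I_\delta=I+\delta\,\beta\circ\lambda .$$
This functional is smooth, coercive and $S$-invariant, and it satisfies the Palais–Smale condition. By symmetric criticality, its critical points solve the equation of Proposition 6 with a forcing coefficient of size $O(\delta)$.

There is $\delta_0\in(0,\eta^2/2)$ such that, for all large $R$ and all $\delta\in[0,\delta_0]$, every critical point of $I_\delta$ with $I_\delta\ge\eta^2$ has $|\lambda|>2$. Otherwise, Proposition 6 would give an element of $\mathcal K$ with $|\lambda|\le2$.

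These points are therefore critical for $I$, at the same level. Applying Proposition 6 again, we obtain:

$(*)$ As $R\to\infty$, all critical values of $I_\delta$ in $[\eta^2,\infty)$ lie within $o(1)$ of the finite set $\mathcal E(\mathcal K)$, uniformly for $\delta\in[0,\delta_0]$.

**Minimax values.** For a closed set $Y=-Y\subset\mathbb B$, let $\operatorname{gen}Y$ be the least $j$ for which there is an odd continuous map $Y\to\mathbb R^j\setminus\{0\}$.

Take $R$ so large that $I\circ h_R<-1$. Let $\Gamma$ be the set of continuous maps $h:\mathbb B\to H_R$ with
$$h(-\alpha)=Sh(\alpha),\qquad h(0)=0,\qquad h|_{\partial\mathbb B}=h_R .$$
It contains the homogeneous extension of $h_R$. For $0\le j<p-\kappa$, define
$$c_j(\delta)=\inf\Big\{\sup_{\mathbb B\setminus Y}I_\delta\circ h:\ h\in\Gamma,\ \operatorname{gen}Y\le j\Big\}.$$

Let $h\in\Gamma$. By Lemma 4, $D\circ h>\eta$ on $\partial\mathbb B$. So $\{D\circ h=\eta\}$ contains the boundary of a bounded symmetric neighbourhood of $0$ in $\mathbb R^p$. By the Borsuk–Ulam theorem it has genus at least $p$.

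The subset on which the odd map $\ell\circ h$ vanishes then has genus at least $p-\kappa$. It is therefore not contained in $Y$, and Lemma 4 gives $c_j(\delta)\ge\eta^2$. Since $I_\delta<\eta^2/2$ at $0$ and on $h_R(\partial\mathbb B)$, the equivariant deformation lemma shows that $c_j(\delta)$ is a critical value.

**The values stay apart.** The function $\delta\mapsto c_j(\delta)$ is $1$-Lipschitz. By $(*)$ and continuity, $c_j(\delta_0)=c_j(0)+o(1)$ as $R\to\infty$.

Given $(h,Y)$ admissible for $c_j$, put $Y'=Y\cup\{|\lambda\circ h|\ge1\}$. Then $\operatorname{gen}Y'\le j+1$, and $I\circ h=I_{\delta_0}\circ h-\delta_0$ off $Y'$. Hence, for $j+1<p-\kappa$,
$$c_{j+1}(0)\le c_j(\delta_0)-\delta_0=c_j(0)-\delta_0+o(1).$$
Since $\delta_0$ is independent of $R$, $(*)$ shows that $\mathcal E(\mathcal K)$ has at least $p-\kappa$ elements. ∎

## 6. Estimates for $\kappa$

Constants are now independent of $d$ and $n$. Set
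$$t=\log r,\qquad F=f^2,\qquad w=f_t/f,\qquad y=r^2F,\qquad Z=r^2(1-F).$$
The profile equation $f_{tt}=(d^2-Z)f$ gives
$$w_t=d^2-w^2-Z,\qquad y_t=2(1+w)y,\qquad Z_t=2Z-2wy. \tag{12}$$

### 6.1. A bound for the profile

**Lemma 7.** For every $w_0\in(0,d)$,
$$\sup Z\le\max\Big\{d^2+w_0^2+2w_0,\ (d^2-w_0^2)\Big(1+\frac1{2w_0}\Big)\Big\}.$$

*Proof.* Since $(r^d(f_t-df))_t=-r^dZf<0$, (F1) gives $0<w<d$. Also $w(-\infty)=d$ and $w(+\infty)=0$.

We first show that $w$ is nonincreasing. By (12),
$$w_{tt}+2ww_t=2y(w-k),\qquad k=(1-F)/F,$$
and $k$ is strictly decreasing. A maximal interval $(a,b)$ on which $w_t>0$ must be bounded. At its endpoints, $w_{tt}(a)\ge0\ge w_{tt}(b)$. This gives $w(a)\ge k(a)>k(b)\ge w(b)$, which is impossible.

The limits of $Z$ are $0$ and $d^2$, so we may assume that it has a maximum point $t_*$. There $Z=wy$, that is, $F=1/(1+w)$. The inequality $Z_{tt}(t_*)\le0$ gives $w_t+2w(1+w)\ge0$, and so
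$$Z\le d^2+w^2+2w\quad\text{at }t_*. \tag{13}$$

Next,
$$\big[f_t^2-d^2F+r^2(F-F^2/2)\big]_t=r^2(2F-F^2).$$
For $t\le t_*$, monotonicity of $w$ gives $F(t)\le F(t_*)e^{2w(t_*)(t-t_*)}$. The function $2F-F^2$ is increasing on $[0,1]$. Integrating up to $t_*$ and dividing by $F(t_*)$ therefore yields
$$w^2-d^2+r^2\Big(1-\frac F2\Big)\le r^2\Big(\frac1{1+w}-\frac F{2+4w}\Big)\quad\text{at }t_*.$$
With $F=1/(1+w)$, this becomes
$$Z\le(d^2-w^2)\Big(1+\frac1{2w}\Big)\quad\text{at }t_*. \tag{14}$$
Use (13) if $w(t_*)\le w_0$, and (14) otherwise. ∎

Below, $\rho$ is a number with $\sup Z<\rho^2$. For $d\ge12$, the choice $w_0=\frac47d^{2/3}$ shows that we may take
$$\rho^2=d^2+0.55\,d^{4/3}. \tag{15}$$
Indeed, $\frac{16}{49}+\frac87\,12^{-2/3}<0.55$ and $\frac78-\frac{16}{49}<0.55$.

### 6.2. Reduction to a scalar form

We use a scalar reduction and point constraints, as in [DLMWY]. Let
$$N=n(n+2d),\qquad G(y)=\frac{Ny}{N+y}.$$
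In the block $k=1$ of (3), write $(a,b)=(c_1,c_{-1})$. We have $q_0(a)\ge0$ and $Na^2+y(a+b)^2\ge G(y)b^2$. So this block is at least
$$\int_{\mathbb R}b_t^2+\big(m^2-r^2+y+G(y)\big)b^2\,dt .$$
The block is also positive if $b=0$ and $a\ne0$. Since $y>(r^2-\rho^2)_+$, the potential above is strictly larger than
$$W(r)=\begin{cases}m^2-r^2,&r\le\rho,\\ m^2-\rho^2+G(r^2-\rho^2),&r\ge\rho.\end{cases}$$
This gives the following counting rule.

**(C)** If $\int(b_t^2+Wb^2)\,dt\ge0$ whenever $b$ vanishes at $k$ prescribed radii, then $\kappa\le k$.

We have $W\ge m^2-r^2$, and the Bessel function $J_m$ solves $b_{tt}=(m^2-r^2)b$. So the integral is nonnegative over any bounded $r$-interval with no zero of $J_m$ in its interior, provided $b$ vanishes at the nonzero endpoints.

We also need a linear lower bound. For $x>0$, the inequality $G(\rho^2(e^x-1))\ge\rho^2x$ is equivalent to $\frac1x-\frac1{e^x-1}\ge\rho^2/N$. The left side of the latter is at least $\frac12-\frac x{12}$. Hence, with $\tau=\log(r/\rho)$,
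$$W\ge m^2-\rho^2+2\rho^2\tau\qquad\text{for }\tau\le3-6\rho^2/N. \tag{16}$$
For $\tau\le0$ this is immediate from the definition of $W$.

### 6.3. Proof of Theorem 1(1)

Take $n=2d-6$, so that $p=3$ and $m=d-6$. By Theorem 2, it suffices to prove $\kappa\le2$. Let $j_{m,k}$ be the positive zeros of $J_m$.

We claim that it is enough to find $r_0\in(m,j_{m,2}]$ and $A>0$ with
$$W(r_0e^\sigma)\ge A^3\sigma-2.3A^2\qquad(0\le\sigma\le4.3/A). \tag{17}$$
Impose $b(j_{m,1})=b(r_0)=0$. The integral in (C) over $r<r_0$ is then nonnegative.

For $r>r_0$, consider the Airy solution $\phi=\mathrm{Ai}+\mathrm{Bi}/50$. The tabulated values
$$\mathrm{Ai}(-2.3)\approx0.0267,\quad \mathrm{Bi}(-2.3)\approx-0.455,\quad \mathrm{Ai}'(2)\approx-0.0531,\quad \mathrm{Bi}'(2)\approx4.10$$
give $\phi(-2.3)>0$ and $\phi'(2)>0$. On $[-2.3,2]$, $\mathrm{Ai}$ is positive and $\phi/\mathrm{Ai}$ is increasing, so $\phi>0$. Picone's identity gives
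$$\int_{-2.3}^2(b'^2+xb^2)\,dx\ge\frac{\phi'(2)}{\phi(2)}b(2)^2\ge0\qquad\text{if }b(-2.3)=0 .$$
With $x=A\sigma-2.3$, this handles the range in (17). At the right end of that range $W>0$, so $r>\rho$ there, and $W$ increases afterwards. This proves the claim.

**Degrees $9$, $10$ and $11$.** Use the following values, where $\rho$ comes from Lemma 7.

| $d$ | $m$ | $N$ | $w_0$ | $\rho^2$ | $j_{m,2}$ | $r_0^2$ | $A$ |
|---|---|---|---|---|---|---|---|
| 9 | 3 | 360 | 2.37 | 91.4 | 9.761… | 95 | 6 |
| 10 | 4 | 476 | 2.57 | 112 | 11.064… | 122 | 6.5 |
| 11 | 5 | 608 | 2.8 | 135 | 12.338… | 152 | 7 |

Each row satisfies $\rho^2-m^2\le2.3A^2$, $A^3\le0.6N$, and
$$\big(\tfrac12A^3-0.7r_0^2-0.3\rho^2\big)^2\le0.72\,r_0^2(r_0^2-\rho^2). \tag{18}$$
The left sides of (18) are below $199$, $336$ and $606$. The right sides exceed $246$, $878$ and $1860$.

Put $x=2\sigma\in[0,1.5]$. The function $\big((1-0.3x)e^x-1-0.7x\big)/x^2$ is concave for $x\ge0$, by its Taylor series. It exceeds $0.18$ at $x=0$ and at $x=1.5$. With $Y=r_0^2e^x-\rho^2>0$, the discriminant condition (18) therefore gives
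$$Y(1-0.3x)\ge r_0^2(1+0.7x+0.18x^2)-\rho^2(1-0.3x)\ge\tfrac12A^3x .$$
Since $A^3\le0.6N$, this implies $G(Y)\ge\frac12A^3x=A^3\sigma$. So (17) holds.

**Degrees $d\ge12$.** The function $\nu\mapsto j_{\nu,2}$ is concave on $[0,\infty)$ [E]. Hence $j_{\nu,2}-\nu$ is concave and positive, and therefore nondecreasing. Since $j_{6,2}=13.589\ldots$, we may take $r_0=d+1.58$. Use (15) and $A^3=2\rho^2$.

Here $N\ge5d^2\ge3\rho^2$. In the range of (17),
$$\tau\le 4.3/288^{1/3}+1.58/12<1 .$$
So (16) applies. Using $\log s\ge1-1/s$, it gives
$$W\ge A^3\sigma-(\rho^4/r_0^2-m^2).$$
Put $x=d^{1/3}>2.289$. Then
$$\frac{\rho^2}{r_0}=d+(0.55x-1.58)\frac d{d+1.58}\le d+0.55x-1.54 .$$
Consequently
$$\rho^4/r_0^2-m^2\le1.1x^4+8.92x^3+0.3025x^2-1.694x-33.6 .$$
On the other hand, $(1+s)^{2/3}\ge1+0.65s$ on $[0,0.11]$, so $2.3A^2\ge3.65x^4+1.3x^2$. Thus $2.3A^2-(\rho^4/r_0^2-m^2)$ is at least
$$(2.55x^4-8.92x^3)+(0.99x^2+1.69x+33.6).$$
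The first bracket has minimum $-27\cdot8.92^4/(256\cdot2.55^3)>-40.3$. The second exceeds $42$. This proves (17), and hence part 1. ∎

### 6.4. Proof of Theorem 1(2) and 1(3)

Use (15). Since $N\ge3d^2$, (16) holds for $\tau\le1/2$. Thus $W\ge0$ for $\tau\ge\tau_*$, where $\tau_*=(\rho^2-m^2)/(2\rho^2)$.

Apply (C) with constraints at the following points:

- the zeros of $J_m$ in $(0,\rho)$;
- the points $\tau=0$ and $\tau=\tau_*$;
- the zeros of $\mathrm{Ai}\big((2\rho^2)^{1/3}(\tau-\tau_*)\big)$ in $(0,\tau_*)$.

By [FLPS], the first set has at most $\frac1\pi\big(\sqrt{\rho^2-m^2}-m\arccos\frac m\rho\big)+\frac14$ elements. The Airy function has $\frac2{3\pi}x^{3/2}+O(1)$ zeros in $[-x,0]$. Therefore
$$\kappa\le\frac\rho\pi\,\Phi(m/\rho)+C,\qquad\Phi(s)=\sqrt{1-s^2}-s\arccos s+\tfrac13(1-s^2)^{3/2}. \tag{19}$$

Let $H(s)=\frac\pi2(1-s)-\Phi(s)$. Since $p=(d-m)/2$ and $\rho/d\to1$, we get, uniformly in $m$,
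$$p-\kappa\ge\frac d\pi H(m/d)-o(d). \tag{20}$$
We have $H(1)=0$ and $H'(s)=s\sqrt{1-s^2}-\arcsin s<0$ on $(0,1)$. So $H>0$ on $[0,1)$. Direct integration gives $\int_0^1H=\pi/16$.

Solutions of different orders are inequivalent. Sum the bound of Theorem 2 over $m\equiv d\pmod 2$ with $0\le m\le d-2$. This gives at least
$$\frac d2\cdot\frac d\pi\cdot\frac\pi{16}-o(d^2)=\Big(\frac1{32}-o(1)\Big)d^2$$
inequivalent non-radial solutions, which is part 2.

For part 3, we show that $\kappa<p$ for every admissible $p$ when $d$ is large. We have $\Phi(s)\le C(1-s^2)^{3/2}$ and $\rho^2-m^2\le0.55d^{4/3}+4dp$. So (19) gives
$$\kappa\le C\big(1+p^{3/2}d^{-1/2}\big).$$
Hence there are absolute constants $p_0$ and $\varepsilon>0$ such that $\kappa<p$ for $p_0\le p\le\varepsilon d$. For large $d$, the range $p\ge\varepsilon d$ is covered by (20).

Finally, let $p\le p_0$. By (16) and the definition of $W$,
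$$W\ge m^2-\rho^2+\rho^2\min(|\tau|,\tfrac12).$$
Let $g$ be the odd function with $g'=(1-|x|)_+$, so that $|g|\le\frac12$. Expanding $\int(b'+gb)^2\ge0$ gives
$$\int b'^2+\min(|x|,1)\,b^2\ge\frac34\int b^2 .$$
With $x=\rho^{2/3}\tau$, it follows that
$$\int(b_t^2+Wb^2)\,dt\ge\Big(\frac34\rho^{4/3}-0.55d^{4/3}-4dp_0\Big)\int b^2\,dt\ge0$$
for large $d$. Thus $\kappa=0<p$, and Theorem 2 completes the proof. ∎

## References

- [AR] A. Ambrosetti, P. Rabinowitz, *Dual variational methods in critical point theory and applications*, J. Funct. Anal. 14 (1973).
- [B] H. Brezis, *Some of my favorite open problems*, Rend. Lincei Mat. Appl. 34 (2023), 307–335.
- [BMR] H. Brezis, F. Merle, T. Rivière, *Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\mathbb R^2$*, Arch. Rational Mech. Anal. 126 (1994), 35–58.
- [BV] M. Badran, J. Van Schaftingen, *Stationary $p$-harmonic maps approaching planar singular harmonic maps to the circle*, arXiv preprint, May 2025.
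- [CLWY] H.-G. Chen, Y. Liu, J. Wei, W. Yang, *On Brezis' open problem 2.4*, arXiv:2610.34979.
- [CWYY] H.-G. Chen, J. Wei, H. Yan, W. Yang, *Finite potential energy for entire solutions of the planar Ginzburg–Landau equation*, arXiv:2607.17490.
- [DLMWY] M. del Pino, Y. Liu, M. Musso, J. Wei, W. Yang, *Nondegeneracy and Morse index of Ginzburg–Landau vortices*, arXiv:2608.04976.
- [E] Á. Elbert, *Concavity of the zeros of Bessel functions*, Studia Sci. Math. Hungar. 12 (1977).
- [FLPS] N. Filonov, M. Levitin, I. Polterovich, D. Sher, *Pólya's conjecture for Euclidean balls*, Invent. Math. 234 (2023).
- [GPS] P. Gravejat, E. Pacherie, D. Smets, *On the stability of the Ginzburg–Landau vortex*, Proc. London Math. Soc. 125 (2022).
- [HH] R.-M. Hervé, M. Hervé, *Étude qualitative des solutions réelles d'une équation différentielle liée à l'équation de Ginzburg–Landau*, Ann. Inst. H. Poincaré Anal. Non Linéaire 11 (1994).
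- [HR] C. Hobby, J. Rice, *A moment problem in $L_1$ approximation*, Proc. Amer. Math. Soc. 16 (1965).
- [LYYYZ] X. Lin, D. Yang, S. Yang, W. Yuan, Y. Zhang, *A solution of Problem 2.5 by Brezis on the planar Ginzburg–Landau equation*, arXiv:2609.19020.
- [M] P. Mironescu, *Les minimiseurs locaux pour l'équation de Ginzburg–Landau sont à symétrie radiale*, C. R. Acad. Sci. Paris 323 (1996).
- [OS] Yu. Ovchinnikov, I. M. Sigal, *Symmetry-breaking solutions of the Ginzburg–Landau equation*, J. Exp. Theor. Phys. 99 (2004).
- [R] D. Rens, *Computer-assisted Morse indices of nonmagnetic Ginzburg–Landau vortices of degrees four through eight*, arXiv:2612.04434.
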